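\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
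\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Uniqueness of CYT and SKT metrics in an Aeppli class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Calabi's uniqueness theorem to non-K\"ahler Calabi--Yau geometry. On a compact complex manifold of any dimension, two Hermitian metrics which are SKT and CYT and have the same Aeppli class differ by an automorphism. Moreover, every solution of the pluriclosed flow which lies in such a class and exists for all time converges to one of these metrics. When the first Chern class vanishes, we obtain analogous results for steady solitons. The main tool is a distance on the Aeppli class which the pluriclosed flow does not increase.
\end{abstract}

\maketitle

\section{Introduction}

Consider a compact connected complex manifold $(M,J)$ of complex dimension $n$ and a Hermitian metric $g$, which we identify with the form $\omega=g(J\cdot,\cdot)$. Exactly one connection preserves $g$ and $J$ and has skew-symmetric torsion \cite{Bi}. This is the \emph{Bismut connection}
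\[
g(\nabla^B_XY,U)=g(\nabla_XY,U)+\tfrac12H(X,Y,U),\qquad H=-d^c\omega=d\omega(J\cdot,J\cdot,J\cdot),
\]
where $\nabla$ is the Levi-Civita connection. One calls $g$ \emph{SKT}, or \emph{pluriclosed}, when $dH=0$. One calls it \emph{CYT} when the Bismut Ricci form
\[
\rho(X,Y)=\tfrac12\sum_i g(R^B(X,Y)Je_i,e_i)
\]
is zero. Metrics with both properties are called \emph{Bismut Hermitian-Einstein} (BHE in short). They are the counterpart of K\"ahler Ricci-flat metrics in pluriclosed geometry, and their existence forces $c_1(M)=0$ in $H^2(M,\R)$.

Brienza, Fino and Grantcharov \cite{BFG} showed that a compact BHE manifold with parallel torsion is covered by the product of a K\"ahler Ricci-flat manifold and a Bismut flat one, and they asked whether there are other examples. Apostolov, Lahdili and Lee \cite{ALL} found infinitely many in dimension three, and further ones appear in \cite{PR}. So BHE metrics are not described by a short list of local models, and one needs a general principle which parametrizes them.

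In the K\"ahler case a Ricci-flat metric is determined by its K\"ahler class, by a theorem of Calabi \cite{Ca}. A pluriclosed metric has instead an \emph{Aeppli class}. Two such metrics have the same class when their difference is
\[
D\alpha:=(d\alpha)^{1,1}
\]
for a real $1$-form $\alpha$. Garcia-Fernandez, Rubio, Shahbazi and Tipler \cite{GRST} proposed Aeppli classes as the setting for the uniqueness problem, and proved uniqueness on complex surfaces. Calabi's argument does not carry over, because the BHE equation is a system for $\alpha$ with no reduction to a scalar equation. Nor can uniqueness hold literally: on the Hopf surface $(\C^2\setminus\{0\})/\la 2\ra$, the group $SL(2,\C)$ moves the standard metric inside its class.

BHE metrics are fixed points of the \emph{pluriclosed flow} of Streets and Tian \cite{ST1,ST2}, which we normalize as
\begin{equation}\label{eq:PCF}
\partial_t\omega=-2\rho^{1,1}.
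\end{equation}
More generally, a pluriclosed metric is a \emph{steady soliton} if $-2\rho^{1,1}=\Lie_X\omega$ for a real holomorphic vector field $X$. Garcia-Fernandez, Jordan and Streets \cite{GJS} asked whether the flow converges to a BHE metric when one exists, and proved convergence on Bismut flat backgrounds. Streets \cite{St3} has recently proved convergence on K\"ahler backgrounds. Zhang and Zhou \cite{ZZ} proved the uniqueness of gradient steady solitons on Hopf surfaces, following work of Apostolov, Streets and Ustinovskiy \cite{ASU} on generalized K\"ahler solitons.

For general BHE metrics in dimension $n\ge3$, the results known to us are local or partial. Lee \cite{Le1,Le2} proved linear stability, and studied dynamical stability and local rigidity within an Aeppli class. For quasi-regular threefolds, \cite{ALL} introduces a Mabuchi functional which is convex along smooth geodesics of positive scalar curvature.

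Our first main result solves the uniqueness problem in every dimension, with no assumption on curvature or symmetry. Its form is that of the theorems of Bando--Mabuchi \cite{BM} and Tian--Zhu \cite{TZ} on Fano manifolds. We write $\Aut_0(M)$ for the identity component of the group of biholomorphisms.

\begin{theorem}\label{thm:unique}
Let $\omega$ and $\omega'$ be BHE metrics with the same Aeppli class on a compact connected complex manifold $M$. Then $\omega'=\Phi^*\omega$ for some $\Phi\in\Aut_0(M)$. If $c_1(M)=0$ in $H^2(M,\R)$, the same holds for any two steady solitons with the same Aeppli class.
\end{theorem}

We deduce this from a statement about the flow. A solution of \eqref{eq:PCF} is \emph{immortal} if it is defined on $[0,\infty)$.

\begin{theorem}\label{thm:flow}
Assume that $c_1(M)=0$ in $H^2(M,\R)$. Let $\omega_*$ be a steady soliton, and let $\omega(t)$ be an immortal solution of \eqref{eq:PCF} in the Aeppli class of $\omega_*$. Then there are $\Phi_t\in\Aut_0(M)$ such that $\Phi_t^*\omega(t)\to\omega_*$ in $C^\infty$. If $\omega_*$ is BHE, then $\omega(t)$ itself converges in $C^\infty$ to $\Phi^*\omega_*$ for some $\Phi\in\Aut_0(M)$.
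\end{theorem}

To prove these theorems we give a path of metrics with $\partial_s\omega_s=D\beta_s$ the length $\int\max_M|\beta_s|_{\omega_s}\,ds$. This defines a distance on the metrics of an Aeppli class.

\begin{theorem}\label{thm:contraction}
Assume that $c_1(M)=0$ in $H^2(M,\R)$. If $\omega^0(t)$ and $\omega^1(t)$, $t\in[0,T]$, are solutions of \eqref{eq:PCF} in the same Aeppli class, then $\dist(\omega^0(t),\omega^1(t))$ is non-increasing.
\end{theorem}

Contraction properties of this kind are known for the Hermitian Yang--Mills flow \cite{Do} and for the Calabi flow \cite{CC}. The infinitesimal form of Theorem \ref{thm:contraction} is a Bochner formula, proved in Section \ref{sec:linear}. The difficulty is that we cannot let a path between the two solutions evolve by \eqref{eq:PCF}, since its intermediate metrics might become singular.

After some preliminary estimates in Section \ref{sec:estimates}, we deal with this in Section \ref{sec:distance}. We add a term which pulls each metric towards an average of the whole path, and we switch it on very slowly where the volume form is large. The new term prevents singularities, and its cost in length is arbitrarily small. In Section \ref{sec:unique} we show that every metric within a fixed distance of a soliton has an immortal and convergent flow, and we deduce Theorems \ref{thm:unique} and \ref{thm:flow}.

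We do not prove long-time existence for arbitrary initial data, and Theorem \ref{thm:unique} does not depend on it. By Theorem \ref{thm:flow}, the question of \cite{GJS} within an Aeppli class is reduced to the following case of the existence conjecture in \cite{ST2}.

\begin{question}
Is every solution of \eqref{eq:PCF} in the Aeppli class of a BHE metric immortal?
\end{question}

\section{The linearized pluriclosed flow}\label{sec:linear}

This section is devoted to a Bochner formula for variations of \eqref{eq:PCF} inside an Aeppli class. From now on $M$ is compact and connected, and $c_1(M)=0$ in $H^2(M,\R)$.

We identify vectors and $1$-forms by means of the metric under consideration. We denote by $\{e_i\}$ an orthonormal frame and use full tensor norms. For a $1$-form $\xi$ and a $2$-form $\eta$ we set
\[
J\xi=-\xi\circ J,\qquad \Lambda\eta=\tfrac12\sum\eta(e_i,Je_i),\qquad H\cdot\eta=\sum H(\cdot,e_i,e_k)\,\eta(e_i,e_k),\qquad \eta[\xi]=\eta(\xi,J\xi).
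\]
The quadratic form $\eta[\,\cdot\,]$ depends only on $\eta^{1,1}$, and $\eta[\,\cdot\,,\cdot\,]$ is its polarization. The Lee form $\theta$ satisfies
\begin{equation}\label{eq:lee}
\begin{gathered}
d^*\omega=-J\theta,\qquad \Lambda\iota_Xd\omega=\theta(X),\qquad \sum H(e_i,Je_i,X)=2\theta(JX),\\
\Lambda dJ\xi=-d^*\xi-\la\theta,\xi\ra .
\end{gathered}
\end{equation}
On functions $d^c=Jd$, and we write
\[
\Delta=\Lambda dd^c=-d^*d-\la\theta,d\,\cdot\,\ra,\qquad \square=\partial_t-\Delta .
\]
In holomorphic coordinates $\Delta$ has no first order terms. The Ricci form of a volume form $\nu$ is given locally by $\Ric(\nu)=-\frac12dd^c\log\nu$. We need the following known identities.

\begin{proposition}[\cite{AI,IP}, see also {\cite[Chapter 8]{GS}}]\label{prop:known}
A pluriclosed metric satisfies
\begin{gather*}
\rho=\Ric(\omega^n)+dJ\theta,\qquad \Lambda dJ\theta=-\tfrac16|H|^2,\\
\rho(X,JX)=\Ric_g(X,X)-\tfrac14|\iota_XH|^2+(\nabla_X\theta)(X).
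\end{gather*}
\end{proposition}

Fix a volume form $\nu$ of total mass one. As $c_1(M)=0$, we can write $\Ric(\nu)=d\kappa_0$. Then
\begin{equation}\label{eq:B}
\rho=dB(\omega),\qquad B(\omega)=\kappa_0-\tfrac12d^c\log\frac{\omega^n}{\nu}+J\theta .
\end{equation}
Hence \eqref{eq:PCF} preserves the Aeppli class. The flow is strictly parabolic \cite{ST1}, so it has unique short-time solutions, which depend smoothly on the initial metric.

Let $\nabla^+=\nabla^B$, and let $\nabla^-$ be the metric connection with torsion $-H$. Thus $\nabla^\pm\xi=\nabla\xi\mp\frac12\iota_\xi H$ on $1$-forms. We introduce the operators
\begin{equation}\label{eq:L}
\begin{split}
L^\pm\xi&=-d^*d\xi-\iota_\theta d\xi\pm\tfrac12H\cdot d\xi+d\Lambda dJ\xi\\
&=-(dd^*+d^*d)\xi-\Lie_\theta\xi\pm\tfrac12H\cdot d\xi .
\end{split}
\end{equation}
By the first line, in holomorphic coordinates $L^\pm\xi$ is the componentwise Laplacian $\Delta\xi$ plus terms which are bilinear in the first derivatives of $g$ and of $\xi$.

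\begin{lemma}\label{lem:linear}
Let $\omega$ be pluriclosed, and let $B'$ be the derivative of $B$ at $\omega$.
\begin{enumerate}
\item For every $1$-form $\beta$, we have $L^-\beta=-2B'(D\beta)+d\Lambda dJ\beta$.
\item If $d\kappa$ has type $(1,1)$, then $L^+\kappa=d^c\Lambda d\kappa+d\Lambda dJ\kappa$.
\item Let $\Omega$ be a local closed real $2$-form with $\Omega^{1,1}=\omega$. If $Z$ is a local holomorphic $(1,0)$-vector field and $\zeta$ is a local holomorphic $1$-form, then $L^-(\iota_Z\Omega+\zeta)=-2\iota_Z\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
We differentiate the identity $\int\Lambda d\xi\,dV=-\int\la\xi,J\theta\ra\,dV$ in the direction of a $(1,1)$-form $\vartheta$. Since $\xi$ is arbitrary, we get
\[
-d^*\vartheta+d^*\big((\Lambda\vartheta)\omega\big)=-J\theta'-(\Lambda\vartheta)J\theta+\iota_\theta\vartheta .
\]
As $d^*(f\omega)=-fJ\theta-d^cf$, it follows that
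\begin{equation}\label{eq:Bprime}
B'(\vartheta)=d^*\vartheta+\iota_\theta\vartheta+\tfrac12d^c\Lambda\vartheta .
\end{equation}

Let $\eta$ be a closed $2$-form and put $\eta^J=\eta(J\cdot,J\cdot)$. We claim that
\begin{equation}\label{eq:kahlerid}
d^*\eta^J+\iota_\theta\eta^J+d^c\Lambda\eta=\tfrac12H\cdot\eta .
\end{equation}
We have $d^*\eta^J=-\sum\iota_{e_i}\nabla^+_{e_i}\eta^J+\frac12H\cdot\eta^J$. Moreover, $d\eta(X,Y,U)$ is the cyclic sum of $(\nabla^+_X\eta)(Y,U)+\sum_kH(X,Y,e_k)\eta(e_k,U)$. By \eqref{eq:lee} and $\nabla^+J=0$, the equation $\frac12\sum d\eta(e_i,Je_i,JX)=0$ reads
\[
\sum(\nabla^+_{e_i}\eta^J)(e_i,X)-(d^c\Lambda\eta)(X)-\eta^J(\theta,X)+\sum H(JX,Je_i,e_k)\eta(e_i,e_k)=0 .
\]
So the left side of \eqref{eq:kahlerid}, evaluated on $X$, is
\[
\tfrac12\sum\big(H(X,Je_i,Je_k)+H(JX,Je_i,e_k)+H(JX,e_i,Je_k)\big)\,\eta(e_i,e_k).
\]
The bracket equals $H(X,e_i,e_k)$, because $H$ has type $(2,1)+(1,2)$. This proves the claim.

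Taking $\eta=d\kappa$ in \eqref{eq:kahlerid} gives (2). Taking $\eta=d\beta$, and $\vartheta=\frac12(\eta+\eta^J)$ in \eqref{eq:Bprime}, gives (1).

For (3), put $b=\iota_Z\Omega+\zeta$, so that $Db=\Lie_Z\omega$. In holomorphic coordinates, let $\ell=\log\det(g_{j\bar k})$, $B_0=-\frac12d^c\ell+J\theta$ and $h=\sum\partial_jZ^j$. Then $dB_0=\rho$, $\Lambda\Lie_Z\omega=Z\ell+h$ and $d^ch=-i\,dh$. Therefore
\[
2B'(Db)=2\Lie_ZB_0+i\,dh=2\iota_Z\rho+i\,d\big(Z\ell+h-2\theta(Z)\big).
\]
On the other hand $Jb=-ib+2i\,\iota_Z\omega$, and so
\[
\Lambda dJb=i\Lambda\Lie_Z\omega-2i\Lambda\iota_Zd\omega=i\big(Z\ell+h-2\theta(Z)\big).
\]
Now (3) follows from (1).
\end{proof}

Formulas closely related to \eqref{eq:bochner} below are known for the $(1,0)$-form potential of a single solution on a K\"ahler background \cite{St1,AFSU,St3}. We shall apply it to variations of solutions, and we need to allow a forcing term.

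\begin{lemma}\label{lem:bochner}
Let $\omega(t)$ be pluriclosed metrics with $\partial_t\omega=-2\rho^{1,1}+\eta$. For all time-dependent $1$-forms $\xi,\beta,\kappa$,
\begin{align}
\square|\xi|^2&=-2|\nabla^\pm\xi|^2+2\la\partial_t\xi-L^\pm\xi,\xi\ra-\eta[\xi],\label{eq:bochner}\\
\square\la\beta,\kappa\ra+\la d\beta,d\kappa\ra&=-2\la(\nabla^-\beta)^T,\nabla^+\kappa\ra-\eta[\beta,\kappa]\label{eq:mixed}\\
&\quad+\la\partial_t\beta-L^-\beta,\kappa\ra+\la\beta,\partial_t\kappa-L^+\kappa\ra,\notag
\end{align}
where $T$ denotes the transpose. Moreover,
\begin{equation}\label{eq:volume}
\square\log\frac{\omega^n}{\nu}=\tfrac13|H|^2-2\Lambda d\kappa_0+\Lambda\eta .
\end{equation}
\end{lemma}

\begin{proof}
Put $L^0=\frac12(L^++L^-)$, $x=\iota_\beta H$ and $y=\iota_\kappa H$. The Weitzenb\"ock formula and the last identity of Proposition \ref{prop:known} give
\[
\square\la\beta,\kappa\ra=-2\la\nabla\beta,\nabla\kappa\ra-\tfrac12\la x,y\ra+\la\partial_t\beta-L^0\beta,\kappa\ra+\la\beta,\partial_t\kappa-L^0\kappa\ra-\eta[\beta,\kappa].
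\]
We also have $\la(L^\pm-L^0)\beta,\kappa\ra=\pm\la y,\nabla\beta\ra$. For $\beta=\kappa=\xi$, completing the square gives \eqref{eq:bochner}. For \eqref{eq:mixed} we use
\begin{align*}
\la d\beta,d\kappa\ra&=2\la\nabla\beta,\nabla\kappa\ra-2\la(\nabla\beta)^T,\nabla\kappa\ra,\\
-2\la(\nabla^-\beta)^T,\nabla^+\kappa\ra&=-2\la(\nabla\beta)^T,\nabla\kappa\ra-\la y,\nabla\beta\ra+\la x,\nabla\kappa\ra-\tfrac12\la x,y\ra .
\end{align*}
Finally, \eqref{eq:volume} follows from $\partial_t\log\omega^n=-2\Lambda\rho+\Lambda\eta$, \eqref{eq:B} and Proposition \ref{prop:known}.
\end{proof}

The equality case of \eqref{eq:bochner} is the source of the automorphisms in Theorem \ref{thm:unique}.

\begin{lemma}\label{lem:parallel}
If $\nabla^-\beta=0$, then $X=-\frac12J\beta$ is a real holomorphic vector field and $D\beta=\Lie_X\omega$.
\end{lemma}

\begin{proof}
Let $Y$ be the vector field dual to $\beta$. For every $U$ we have $[Y,U]=\nabla^+_YU-\nabla^-_UY=\nabla^+_YU$. Hence $Y$ is holomorphic, and so is $JY$. Since $d\beta=-\iota_YH$ and $\iota_{JY}\omega=-\beta$,
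\[
\Lie_{JY}\omega=(-d\beta+\iota_{JY}d\omega)^{1,1}=-D\beta+(\iota_YH)^{1,1}=-2D\beta .\qedhere
\]
\end{proof}

\section{Estimates via the generalized metric}\label{sec:estimates}

Here we adapt two estimates for the pluriclosed flow to equations with a forcing term. Without forcing they are due to Streets \cite{St1}, Jordan--Streets \cite{JS} and Garcia-Fernandez--Jordan--Streets \cite{GJS}, from whom we also take the Hermitian form $G$ below. We use the linear parabolic theory (Krylov--Safonov, $L^p$ and Schauder estimates) as in \cite{Li}.

On a coordinate ball, a pluriclosed metric is the $(1,1)$-part of a closed real $2$-form $\Omega$. The \emph{generalized metric} of $\Omega$ is the Hermitian form on $T^{1,0}\oplus(T^{1,0})^*$ given by
\[
G_\Omega(Z,\zeta)=|\iota_Z\Omega+\zeta|_g^2=|Z|_g^2+|\iota_Z\Omega^{2,0}+\zeta|^2_g .
\]
It determines $\Omega$, and its determinant in holomorphic coordinates is a universal constant.

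Let $\omega^0(t)$, $t\in[0,T]$, be a solution of \eqref{eq:PCF}. On each ball of a finite atlas we choose closed forms $\Omega^0(t)$, smooth up to the boundary, with $(1,1)$-part $\omega^0(t)$ and $\partial_t\Omega^0=-2\rho(\omega^0)$. For a metric $\omega=\omega^0+D\alpha$ we put $\Omega=\Omega^0+d\alpha$, and we define
\[
\tau=\text{the largest eigenvalue of $G_\Omega$ with respect to $G_{\Omega^0}$}.
\]
A change in the $(2,0)$-part of $\Omega^0$ can be absorbed in $\zeta$, so $\tau$ is a continuous function on $M$. Testing with $Z=0$, and with $\zeta=-\iota_Z(\Omega^0)^{2,0}$, we find
\begin{equation}\label{eq:tau}
\tau\ge1,\qquad \tau^{-1}\omega^0\le\omega\le\tau\omega^0,\qquad |d\alpha|_{g^0}\le C(n)\,\tau .
\end{equation}
For a complex $1$-form $b$ we put $\eta[b]=\eta[\re b]+\eta[\im b]$, and we extend inner products as Hermitian ones.

\begin{lemma}\label{lem:schwarz}
Suppose that $\partial_t\Omega=-2\rho+\Xi$. Let $(Z,\zeta)\neq0$ have constant coefficients in a chart, and put $b=\iota_Z\Omega+\zeta$ and $b^0=\iota_Z\Omega^0+\zeta$. Then
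\[
\square\log\frac{|b|_g^2}{|b^0|^2_{g^0}}\le C_1(1+\Lambda\omega^0)+\frac{2\re\la\iota_Z\Xi,b\ra-\Xi[b]}{|b|^2},
\]
where $C_1>0$ depends only on the forms $\Omega^0(t)$.
\end{lemma}

\begin{proof}
For any time-independent holomorphic $(Z,\zeta)$, Lemma \ref{lem:linear}(3) gives $\partial_tb-L^-b=\iota_Z\Xi$. By \eqref{eq:bochner},
\begin{equation}\label{eq:subsol}
\square|b|^2\le2\re\la\iota_Z\Xi,b\ra-\Xi[b].
\end{equation}
Multiplying $(Z,\zeta)$ by $e^h$, with $h$ holomorphic, changes neither $\square\log|b|^2$ nor the last term in the statement. We can choose $h$ so that $d|b|^2=0$ at a given point, and there $\square\log|b|^2=|b|^{-2}\square|b|^2$. It remains to note that the derivatives of $\log|b^0|^2_{g^0}$ are bounded independently of the constant vector $(Z,\zeta)$.
\end{proof}

If $(Z,\zeta)$ realizes $\tau$ at a point, the function in Lemma \ref{lem:schwarz} touches $\log\tau$ from below there. Inequalities for $\square\log\tau$ will refer to this function, which is enough for the maximum principle.

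In the next lemma, $\partial$ denotes all first spatial derivatives, and norms are Euclidean.

\begin{lemma}\label{lem:regularity}
Let $\Omega$ be a smooth family of closed $2$-forms with positive $(1,1)$-part, and $\psi$ a smooth function, on $\{|z|\le1\}\times[0,t_1]$. Suppose that $\partial_t\Omega=-2\rho+\Xi$ and
\[
|\Omega|+|g^{-1}|+|\psi|+|\square\psi|\le A,\qquad |\Xi|\le A(1+|\partial\Omega|+|\partial\psi|).
\]
Then $|\partial\Omega|+|\partial\psi|\le C(n,A)(1+t^{-1/2})$ for $|z|\le\frac12$. If $\Xi=0$, then also $|\partial^m\Omega|\le C(n,m,A)(1+t^{-m/2})$ there, for every $m$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:linear}(3) with constant $Z$, the components of $\Omega$ satisfy
\begin{equation}\label{eq:system}
\square\Omega=Q+\Xi,
\end{equation}
where $Q$ is quadratic in $\partial\Omega$, with coefficients depending smoothly on $g$. Put $N=|\partial\Omega|+|\partial\psi|$ and $r=\min(1-|z|,\sqrt t)$. We show that $rN\le C(n,A)$.

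Suppose not, and take a sequence of solutions with $\max rN\to\infty$. Rescale the coordinates parabolically around a maximum point of $rN$, so that $N=1$ there. Then $N\le2$ on backward cylinders which exhaust $\C^n\times(-\infty,0]$, and the rescaled $\Xi$ and $\square\psi$ tend to zero uniformly. The right side of \eqref{eq:system} is bounded. The Krylov--Safonov estimate, followed by the $L^p$ estimates, bounds $\Omega$, $\psi$ and their first spatial derivatives in a H\"older norm. So we can pass to a bounded limit on $\C^n\times(-\infty,0]$ with $\partial_t\Omega=-2\rho$, $\square\psi=0$ and $N(0,0)=1$. The limit is smooth by the Schauder estimates.

By \eqref{eq:subsol}, for each constant $v=(Z,\zeta)$ the function $G_\Omega(v)$ is a bounded subsolution of the uniformly parabolic operator $\square$. Let $S(v)$ be its supremum. We apply the weak Harnack inequality to $S(v)-G_\Omega(v)$. It shows that, for each $\epsilon>0$, the proportion of $\{|z|<R\}\times(-3R^2,-2R^2)$ on which $G_\Omega(v)<S(v)-\epsilon$ tends to zero as $R\to\infty$. Hence there is a sequence of points along which $G_\Omega(v)\to S(v)$ for all $v$ in a countable dense set, and therefore for all $v$.

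Thus $S$ is a Hermitian form with $G_\Omega\le S$ and $\det G_\Omega=\det S$ everywhere. So $G_\Omega=S$, and $\Omega$ is constant. Then $\psi$ is a bounded ancient solution of a heat equation with constant coefficients, so it is constant too. This contradicts $N(0,0)=1$.

The last statement follows from the linear estimates for \eqref{eq:system} on cylinders of radius $r/2$.
\end{proof}

\section{A distance which does not increase along the flow}\label{sec:distance}

In this section we prove Theorem \ref{thm:contraction}. All pluriclosed metrics below belong to one Aeppli class.

\begin{definition}
A \emph{path} from $\omega_0$ to $\omega_1$ is a family of smooth $1$-forms $\beta_s$, $s\in[0,1]$, continuous in the $C^\infty$ topology, such that $\omega_s=\omega_0+D\int_0^s\beta_r\,dr$ is positive for all $s$ and ends at $\omega_1$. Its \emph{length} is $\int_0^1\max_M|\beta_s|_{g_s}ds$. We denote by $\dist(\omega_0,\omega_1)$ the infimum of the lengths of such paths.
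\end{definition}

Linear interpolation shows that $\dist$ is finite. Paths can be reparametrized without changing their length. In particular they can be concatenated, and if $R>\dist(\omega_0,\omega_1)$ there is a path with $|\beta_s|_{g_s}\le R$ for all $s$. Clearly $\dist$ is invariant under pull-back by automorphisms.

\begin{lemma}\label{lem:distance}
\begin{enumerate}
\item Let $\Lambda$, $\theta$ and $dV$ refer to any Hermitian metric $g$. Let $\mu=e^{-f}dV$, with $f$ smooth, and put $I=\int|\theta-df|^2d\mu$. Then
\[
\Big|\Big(\int\Lambda\omega_1\,d\mu\Big)^{1/2}-\Big(\int\Lambda\omega_0\,d\mu\Big)^{1/2}\Big|\le\tfrac12\sqrt I\,\dist(\omega_0,\omega_1).
\]
In particular, $\dist$ is a distance.
\item The Aeppli class is closed in $C^\infty$. If $\omega_j\to\omega$ in $C^\infty$ inside the class, then $\omega_j=\omega+D\alpha_j$ with $\alpha_j\to0$ in $C^\infty$, and $\dist(\omega_j,\omega)\to0$.
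\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:lee}, every $1$-form $\xi$ satisfies
\begin{equation}\label{eq:parts}
\int\Lambda d\xi\,d\mu=\int\la J\xi,\theta-df\ra\,d\mu .
\end{equation}
Along a path put $A(s)=\int\Lambda\omega_s\,d\mu$. Since $|\beta_s|^2_g\le|\beta_s|^2_{g_s}\Lambda\omega_s$, we get $|A'|\le\sqrt{AI}\,\max|\beta_s|_{g_s}$. Integrating gives the inequality. As $g$ and $\mu$ are arbitrary, $\dist(\omega_0,\omega_1)=0$ forces $\omega_0=\omega_1$.

Aeppli cohomology is finite dimensional, so the image of $D$ has finite codimension in the Fr\'echet space $\ker dd^c$. Hence it is closed, and (2) follows from the open mapping theorem.
\end{proof}

We now define a flow of paths. Let $\omega^0(t),\omega^1(t)$ be as in Theorem \ref{thm:contraction}, and let $R>\dist(\omega^0(0),\omega^1(0))$. Choose a path $\beta_s(0)$ from $\omega^0(0)$ to $\omega^1(0)$ with $|\beta_s(0)|\le R$. Define $\alpha^*(t)$ by
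\[
\alpha^*(0)=\int_0^1\beta_s(0)\,ds,\qquad \partial_t\alpha^*=-2\big(B(\omega^1)-B(\omega^0)\big),
\]
so that $D\alpha^*=\omega^1-\omega^0$. Put $\wh\Omega_s=\Omega^0+s\,d\alpha^*$. Its $(1,1)$-part is $\wh\omega_s=(1-s)\omega^0+s\omega^1$.

For any family $f_s$ we use the average
\[
\wt f=\tfrac12f_0+\tfrac12\int_0^1f_r\,dr .
\]
Given $1$-forms $\beta_s(t)$, we set
\[
\alpha_s=\int_0^s\beta_r\,dr,\qquad \Omega_s=\Omega^0+d\alpha_s,\qquad \omega_s=\omega^0+D\alpha_s,\qquad a_s=\wt\alpha-\alpha_s .
\]
Then $\partial_sa=-\beta$ and $da=\wt\Omega-\Omega$. If all the $\omega_s$ are positive, then $\wt\omega\ge\frac12\omega^0$. We usually omit the index $s$, and all operators and norms refer to $\omega_s(t)$.

Let $K=16nC_1$, with $C_1$ from Lemma \ref{lem:schwarz}. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$, $\chi=1$ on $[2,\infty)$ and $|\chi'|\le2$. For $0<\delta<1$ put
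\[
k(u)=K\chi(\delta\log u)^2,\qquad q(u)=4K\delta^2u^{-2}\chi'(\delta\log u)^2,\qquad E=e^{2/\delta},
\]
with $k=q=0$ for $u\le0$. Then $k=0$ for $u\le e^{1/\delta}$, while $k=K$ and $q=0$ for $u\ge E$. Moreover,
\begin{equation}\label{eq:q}
(k')^2=kq,\qquad 0\le q\le16K\delta^2u^{-2}.
\end{equation}
We consider the following system for $1$-forms $\beta_s(t)$ and functions $\psi_s(t)$:
\begin{equation}\label{eq:pathflow}
\begin{aligned}
\partial_t\beta&=L^-\beta+F,&\qquad F&=\partial_s\big(\delta(s\alpha^*-\alpha)+k(u)\,a\big),\\
\square\psi&=\Lambda d\kappa_0,& u&=\log\frac{\omega^n}{\nu}+2\psi .
\end{aligned}
\end{equation}
The initial value of $\psi$ is a constant, independent of $s$ and $\delta$, such that $u\ge1+n(K+1)T$ at $t=0$. Without the forcing terms, $u/2$ would solve the dilaton flow of \cite{St2}. With $\varphi=\partial_s\psi$ we have
\begin{equation}\label{eq:F}
\begin{gathered}
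F=\delta\alpha^*-(\delta+k)\beta+k'(u)(\partial_su)\,a,\qquad \partial_su=\Lambda d\beta+2\varphi,\\
\square\varphi=-\tfrac12\la d\beta,d\kappa_0+dd^c\psi\ra .
\end{gathered}
\end{equation}
In the rest of this section, $C$ denotes constants which depend on the data fixed above but not on $\delta$. Constants $C_\delta$ may also depend on $\delta$. Neither depends on the existence time of \eqref{eq:pathflow}.

\begin{lemma}\label{lem:short}
The system \eqref{eq:pathflow} has a short-time solution with $\omega_s>0$, which is smooth in $(x,t)$ with all derivatives continuous in $s$. For small $\delta$, and as long as the solution exists in $[0,T]$, the family $\beta_s(t)$ is a path from $\omega^0(t)$ to $\omega^1(t)$, and
\begin{equation}\label{eq:Xi}
\partial_t\Omega=-2\rho+\Xi,\qquad \Xi=\delta(\wh\Omega-\Omega)+k(\wt\Omega-\Omega)+k'\,du\wedge a .
\end{equation}
\end{lemma}

\begin{proof}
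The function $\psi_0$ is determined by $\omega^0$. We take $U=(\beta,\varphi)$ as the unknown, and recover $\alpha$ and $\psi$ by integrating in $s$. The system becomes $\partial_tU=\mathcal N(U)$, where $\mathcal N(U)_s$ depends smoothly on the spatial $2$-jets of $U_s$ and of $\int_0^sU_r\,dr$, and on the value of $\wt\alpha$.

We work with continuous maps from $[0,1]$ to the parabolic H\"older space $C^{2+\gamma}(M\times[0,t_0])$. The linearization of $\partial_t-\mathcal N$ is a sum $P+P'+P''$. Here $P$ acts for each $s$ as $\square$ plus lower order terms, $P'$ is a second order operator composed with $\int_0^s$, and $P''$ has order zero. With zero initial data, $P$ is invertible by Schauder theory. The $m$-th power of $P^{-1}P'$ has norm at most $C_\delta^m/m!$, so $P+P'$ is invertible, uniformly for small $t_0$. The norm of $P''$ tends to zero with $t_0$, and so does the error of the approximate solution $U(0)+t\,\mathcal N(U(0))$. The inverse function theorem gives a solution for small $t_0$. The same linear estimates, applied to difference quotients, give its smoothness.

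The function $u_0$ does not depend on $\delta$, so $k(u_0)=0$ for small $\delta$. By Lemma \ref{lem:linear}(1) we have $dL^-\beta=-2\partial_s\rho$. Applying $d$ to the first equation of \eqref{eq:pathflow} and integrating in $s$, we obtain \eqref{eq:Xi}.

As long as $u_1<e^{1/\delta}$, the metric $\omega_1$ solves the strictly parabolic equation $\partial_t\omega=-2\rho^{1,1}+\delta(\omega^1-\omega)$. By uniqueness $\omega_1=\omega^1$, and then $u_1$ is bounded independently of $\delta$. For small $\delta$, this therefore persists on the whole interval of existence.
\end{proof}

The next lemma shows that the forcing terms hardly affect the length.

\begin{lemma}\label{lem:length}
For small $\delta$, and as long as the solution exists in $[0,T]$, we have
\[
|\beta|^2\le R^2+C\delta,\qquad |\psi|+|\varphi|\le C,\qquad u\ge1 .
\]
\end{lemma}

\begin{proof}
By continuity, it suffices to prove these bounds on any time interval $[0,t_1]$ on which
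\begin{equation}\label{eq:bootstrap}
|\beta|\le2R,\qquad |\varphi|\le\delta^{-1/2}\qquad\text{for all }s,
\end{equation}
since for small $\delta$ they improve \eqref{eq:bootstrap}.

We can write $a_s=\int_0^1c(s,r)\beta_r\,dr$ with $|c|\le1$. Hence, for every vector $X$,
\begin{equation}\label{eq:a}
|a(X)|\le2R\int_0^1|X|_{g_r}\,dr\le3R\,|X|_{\wt g}.
\end{equation}
This inequality is the reason for pulling towards the average of the path. Together with \eqref{eq:q} it gives
\[
|k'(du\wedge a)(X,JX)|\le\tfrac k2|X|^2_{\wt g}+Cq|du|^2|X|^2 .
\]
So $\eta=\Xi^{1,1}$ satisfies
\begin{equation}\label{eq:eta}
\eta\ge\delta\wh\omega+\tfrac k2\wt\omega-\big(\delta+k+Cq|du|^2\big)\omega .
\end{equation}
By \eqref{eq:volume},
\begin{equation}\label{eq:u}
\square u\ge\tfrac13|H|^2+\delta\Lambda\wh\omega+\tfrac k2\Lambda\wt\omega-n(K+1)-Cq|du|^2 .
\end{equation}
The minimum principle gives $u\ge1$.

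All the error terms will be controlled by $W=q\,(|H|^2+|du|^2)$. To handle $W$ we use the barrier
\[
\Gamma(u)=\delta^2\log\frac{u(1+E)}{u+E}.
\]
For $u\ge1$ we have $0\le\Gamma\le3\delta$, $0<\Gamma'\le\delta^2$ and $\Gamma''<0$. For $1\le u\le E$ we have $\Gamma'\ge\delta^2/(2u)$ and $-\Gamma''\ge\delta^2/(2u^2)$. So $q\le32K\min(\Gamma',-\Gamma'')$ for all $u\ge1$. For small $\delta$, \eqref{eq:u} now gives
\[
\square\Gamma(u)=\Gamma'\square u-\Gamma''|du|^2\ge\frac{W}{96K}-C\delta^2 .
\]
Let $A_1,A_2\ge0$ be constants. The maximum principle, applied to $f-96KA_2\Gamma(u)$, shows that
\begin{equation}\label{eq:MP}
\square f\le A_1+A_2W\quad\Longrightarrow\quad f\le\max f(0)+A_1T+CA_2\delta .
\end{equation}

Let $\xi$ be any $1$-form. By \eqref{eq:q} and \eqref{eq:a},
\[
2\delta\la\alpha^*,\xi\ra\le\delta\,\wh\omega[\xi]+C\delta,\qquad 2k'(\partial_su)\la a,\xi\ra\le\tfrac k2\,\wt\omega[\xi]+Cq(\partial_su)^2 .
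\]
By \eqref{eq:F} and \eqref{eq:bootstrap},
\[
q(\partial_su)^2\le Cq\big(|\nabla^-\beta|^2+|H|^2+\varphi^2\big)\le C\big(\delta^2|\nabla^-\beta|^2+W+\delta\big).
\]
Combining these with \eqref{eq:eta}, we obtain
\begin{equation}\label{eq:key}
2\la F,\xi\ra-\eta[\xi]\le(\delta+k)\big(|\xi|^2-2\la\beta,\xi\ra\big)+C\big(\delta+\delta^2|\nabla^-\beta|^2+(1+|\xi|^2)W\big).
\end{equation}
For $\xi=\beta$ the first term on the right is non-positive. So \eqref{eq:bochner} gives $\square|\beta|^2\le C(\delta+W)$ for small $\delta$, and \eqref{eq:MP} gives $|\beta|^2\le R^2+C\delta$.

It remains to bound $\varphi$. Let $p$ solve $\square p=\Lambda dJ\kappa_0$ with $p(0)=0$, and put $\kappa=\kappa_0+d^c\psi+dp$. Then $d\kappa$ has type $(1,1)$, $\partial_t\psi=\Lambda d\kappa$ and $\partial_tp=\Lambda dJ\kappa$. So $\partial_t\kappa=L^+\kappa$ by Lemma \ref{lem:linear}(2). By \eqref{eq:bochner} and \eqref{eq:eta}, the function $f=e^{-(K+1)t}|\kappa|^2$ satisfies $\square f\le C(\sup f)W$. Hence $\sup f\le C+C\delta\sup f$ by \eqref{eq:MP}, and $|\kappa|\le C$ for small $\delta$.

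Now consider
\[
f_\pm=|\beta|^2+|\kappa|^2\pm\big(\la\beta,\kappa\ra-2\varphi\big).
\]
By \eqref{eq:F} we have $\square(-2\varphi)=\la d\beta,d\kappa\ra$. So \eqref{eq:bochner} and \eqref{eq:mixed} give
\[
\square f_\pm\le-|\nabla^-\beta|^2-|\nabla^+\kappa|^2-\tfrac12\eta[\kappa]+\tfrac12\sum_{\xi=\beta,\ \beta\pm\kappa}\big(2\la F,\xi\ra-\eta[\xi]\big).
\]
By \eqref{eq:eta} and \eqref{eq:key}, the right side is at most $C(1+W)$ for small $\delta$. Hence $f_\pm\le C$ by \eqref{eq:MP}. This bounds $\varphi$, and therefore also $\psi_s=\psi_0+\int_0^s\varphi_r\,dr$.
\end{proof}

We next show that the forcing terms prevent singularities.

\begin{lemma}\label{lem:global}
For small $\delta$, the solution of \eqref{eq:pathflow} exists on all of $[0,T]$.
\end{lemma}

\begin{proof}
We first bound the functions $\tau_s$ associated with $\Omega_s$. Let $b$ and $b^0$ be as in Lemma \ref{lem:schwarz}. Take any $2$-form $\Omega'$ with positive $(1,1)$-part $\omega'$, and put $b'=\iota_Z\Omega'+\zeta$. Since $|\la b',b\ra|^2\le|b'|^2_{g'}\,\omega'[b]$,
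\begin{align*}
2\re\la\iota_Z(\Omega'-\Omega),b\ra-(\omega'-\omega)[b]&=2\re\la b',b\ra-\omega'[b]-|b|^2\\
&\le2|b'|^2_{g'}-\tfrac12\omega'[b].
\end{align*}
We apply this to $\wh\Omega$ and to each $\Omega_r$, and we average in $r$. The first two terms of $\Xi$ in \eqref{eq:Xi} then contribute to $2\re\la\iota_Z\Xi,b\ra-\Xi[b]$ at most
\[
(C+2k\wt\tau)\,|b^0|^2_{g^0}-\tfrac k2\,\wt\omega[b].
\]
We also have $|Z|_g\le|b|$ and $|Z|^2_{\wt g}\le\wt\tau\,|b^0|^2_{g^0}$. By \eqref{eq:a}, the third term of $\Xi$ contributes at most
\[
C\sqrt{kq}\,|du|\,|b|\,\big(\wt\omega[b]^{1/2}+|Z|_{\wt g}\big)\le\tfrac k2\,\wt\omega[b]+k\wt\tau\,|b^0|^2_{g^0}+Cq|du|^2|b|^2 .
\]
Thus Lemma \ref{lem:schwarz} gives
\begin{equation}\label{eq:logtau}
\square\log\tau\le C_1\Lambda\omega^0+C+3k\,\frac{\wt\tau}{\tau}+Cq|du|^2 .
\end{equation}

Let $\Psi(u)=\frac{u}{2n}-Ae^{-u}$, where $A=A(\delta)$ is so large that $Ae^{-E}\ge1$ and $\delta Ae^{-E}\wh\omega\ge C_1\omega^0$. Then
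\[
\Psi'(u)\big(\delta\wh\omega+\tfrac k4\wt\omega\big)\ge C_1\omega^0 .
\]
For $u\le E$ this follows from the choice of $A$. For $u\ge E$ it follows from $k=16nC_1$ and $\wt\omega\ge\frac12\omega^0$. On the support of $q$ we have $1+\Psi'\le-3\Psi''$, and $q\le C\delta^2$. So, for small $\delta$, the term $\Psi''|du|^2$ absorbs the gradient terms coming from \eqref{eq:u} and \eqref{eq:logtau}. We obtain
\begin{equation}\label{eq:barrier}
\square\big(\log\tau-\Psi(u)\big)\le C_\delta+k\Big(3\,\frac{\wt\tau}{\tau}-\frac1{8n}\Lambda\wt\omega\Big).
\end{equation}

Suppose that, at some time, $\log\tau-\Psi(u)$ attains its maximum over $M\times[0,1]$ at $(x,s)$. Recall that $|\psi|\le C$ and $u\ge1$. At $x$ we then have, for every $r$,
\[
\frac{\tau_r}{\tau_s}\le e^{\Psi(u_r)-\Psi(u_s)}\le C_\delta\Big(\frac{\omega_r^n}{\omega_s^n}\Big)^{\frac1{2n}}\le C_\delta(\Lambda\omega_r)^{1/2}.
\]
Averaging in $r$ gives $\wt\tau/\tau\le C_\delta(\Lambda\wt\omega)^{1/2}$. So the right side of \eqref{eq:barrier} is at most $C_\delta$ at this point. By the maximum principle and \eqref{eq:tau},
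\[
\log\tau\le\frac u{2n}+C_\delta\le\frac12\log\tau+C_\delta .
\]
Hence $\tau\le C_\delta$.

Now $\Omega$, $g^{-1}$, $\beta$, $a$, $\psi$, $\square\psi$ and $\varphi$ are bounded, uniformly in $s$, and $|\Xi|\le C_\delta(1+|\partial\Omega|+|\partial\psi|)$. Lemma \ref{lem:regularity} bounds $\partial\Omega$ and $\partial\psi$ away from $t=0$. The equation for $\beta$ is linear in $\partial\beta$, with bounded coefficients. So the Krylov--Safonov and $L^p$ estimates bound $\Omega$, $\psi$ and $\beta$ in the parabolic H\"older space $C^{1+\gamma}$.

Suppose that they are bounded in $C^{m+\gamma}$, uniformly in $s$. The Schauder estimates for \eqref{eq:system} and for the equation of $\psi$ bound $\Omega$ and $\psi$ in $C^{m+1+\gamma}$. Then \eqref{eq:F} gives the same bound for $\varphi$, and \eqref{eq:pathflow} gives it for $\beta$. So all derivatives are bounded, and by Lemma \ref{lem:short} the solution can be continued up to time $T$.
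\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contraction}]
By Lemmas \ref{lem:short}--\ref{lem:global}, $\beta_s(T)$ is a path from $\omega^0(T)$ to $\omega^1(T)$ of length at most $(R^2+C\delta)^{1/2}$. We let $\delta\to0$, and then $R\to\dist(\omega^0(0),\omega^1(0))$. The same argument applies to every subinterval of $[0,T]$.
\end{proof}

\section{Uniqueness of Bismut Hermitian-Einstein metrics and of steady solitons}\label{sec:unique}

We now turn to Theorems \ref{thm:unique} and \ref{thm:flow}. Fix a steady soliton $\omega_*$ with vector field $X$. Let $\cG$ be the closed subgroup of $\Aut_0(M)$ which preserves its Aeppli class, and put
\[
\cO=\{\Phi^*\omega_*:\Phi\in\cG\}.
\]
The solution starting at $\omega_*$ is $\omega_*(t)=\exp(tX)^*\omega_*$. Since the flow preserves the class, $\exp(tX)\in\cG$. So solutions starting in $\cO$ remain in $\cO$. By Theorem \ref{thm:contraction}, $\dist(\omega(t),\cO)$ is non-increasing along every solution in the class.

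We first study metrics which are close to $\cO$ for $\dist$. No pointwise bound on them is assumed. As in \cite{St3}, we prove an integral estimate and then pass to a pointwise one. Here the integral estimate comes from the entropy of a solution of the conjugate heat equation.

\begin{proposition}\label{prop:immortal}
There is $\varepsilon>0$ such that every solution of \eqref{eq:PCF} with $\dist(\omega(0),\cO)<\varepsilon$ is immortal.
\end{proposition}

\begin{proof}
Suppose that the maximal existence time $T$ is finite. After translating time and pulling back by an element of $\cG$, we may assume that $T\le1$ and $\dist(\omega(t),\omega_*(t))<\varepsilon$ on $[0,T)$. In this proof, constants $C$ depend only on $\omega_*(t)$ for $t\in[0,1]$ and on $\nu,\kappa_0$. Constants $C'$ may also depend on $\omega(0)$.

We use Section \ref{sec:estimates} with $\omega^0=\omega_*(t)$ and $\partial_t\alpha=-2(B(\omega)-B(\omega^0))$, so that $\Xi=0$. Let $w$ solve
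\[
\square w=C_1(1+\Lambda\omega^0),\qquad w(0)=\max\log\tau(0).
\]
Then $0\le\log\tau\le w$ by Lemma \ref{lem:schwarz}.

Next let $p$ solve $\square p=\Lambda dJB(\omega)$ with $p(0)=0$, and put $v=B(\omega)+dp$. Then $dv=\rho$, and $\partial_tv=L^-v$ by Lemma \ref{lem:linear}(1). So $|v|\le C'$ by \eqref{eq:bochner}.

Fix $t_1<T$ and put $N=4n+2$. Solving the adjoint equation backwards in time, we find smooth positive probability measures $\mu_t=m_t\nu$, $t\in[0,t_1]$, such that
\[
m_{t_1}=\frac{e^{Nw(t_1)}}{\int e^{Nw(t_1)}\nu},\qquad \frac d{dt}\int h\,d\mu_t=\int\square h\,d\mu_t\quad\text{for all smooth }h .
\]
Write $\mu_t=e^{-f}dV$, and put $I=\int|\theta-df|^2d\mu_t$ and $\cE=\int\log m_t\,d\mu_t\ge0$. Lemma \ref{lem:distance}(1) and \eqref{eq:parts} give
\[
\int\Lambda\omega^0\,d\mu_t\le2n+\varepsilon^2I,\qquad \Big|\int\Lambda\rho\,d\mu_t\Big|\le C'\sqrt I .
\]
We have $d\log m_t=(\theta-df)-\theta+d\log(\omega^n/\nu)$. By \eqref{eq:parts}, \eqref{eq:B} and Proposition \ref{prop:known},
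\begin{align*}
\frac{d\cE}{dt}=-\int\Delta\log m_t\,d\mu_t&=I+\int\big(2\Lambda\rho-2\Lambda d\kappa_0+\tfrac16|H|^2\big)d\mu_t\\
&\ge(1-C\varepsilon^2)I-C'\sqrt I-C .
\end{align*}
If $C\varepsilon^2\le\frac14$, the right side is at least $\frac12I-C'$. Hence $\int_0^{t_1}I\,dt\le2\cE(t_1)+C'$, and
\[
\int w\,d\mu_{t_1}\le C'+2C_1\varepsilon^2\cE(t_1).
\]
We also require $2NC_1\varepsilon^2\le1$. Neither condition on $\varepsilon$ involves $\omega(0)$. Then, for every $t_1<T$,
\begin{equation}\label{eq:exp}
\log\int e^{Nw(t_1)}\nu=N\int w\,d\mu_{t_1}-\cE(t_1)\le C' .
\end{equation}

Let $S$ be the maximum of $w$ on $M\times[0,t_1]$, attained at $(x_2,t_2)$, and suppose that $S>2w(0)+1$. Take a unit coordinate ball centred at $x_2$, from a uniform family of charts, and consider $h=w-\frac S2-S|z|^2$. This function is non-positive on the parabolic boundary of $\{|z|<1\}\times(0,t_2]$, and it equals $S/2$ at $(x_2,t_2)$. Let $(a^{ij})$ be the real coefficient matrix of $\Delta$. The parabolic Aleksandrov--Bakelman--Pucci estimate of Krylov and Tso \cite{Ts,Li} states that
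\[
(\sup h)^{2n+1}\le C(n)\iint_{\{h>0\}}\frac{(\square h)_+^{2n+1}}{\det(a^{ij})}\,dx\,dt .
\]
By \eqref{eq:tau}, the eigenvalues of $(a^{ij})$ lie between $C^{-1}e^{-w}$ and $Ce^w$, and $\square h\le CSe^w$. Using \eqref{eq:exp}, we get
\[
1\le C\iint_{\{w>S/2\}}e^{(4n+1)w}\,\nu\,dt\le C'e^{-S/2}.
\]
So $w$, and hence $\tau$, is bounded on $[0,T)$. By Lemma \ref{lem:regularity} the solution extends past $T$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:local}
If $\dist(\omega(0),\cO)<\varepsilon$, there are $\Phi_t\in\cG$ such that $\Phi_t^*\omega(t)\to\omega_*$ in $C^\infty$. If $\omega_*$ is BHE, the metrics $\omega(t)$ are moreover uniformly equivalent to $\omega_*$.
\end{proposition}

\begin{proof}
After a pull-back, there is a path $\beta_s(0)$ of length less than $\varepsilon$ from $\omega_*$ to $\omega(0)$. Let $R=\max_{s,x}|\beta_s(0)|$. By Proposition \ref{prop:immortal}, the metrics on this path give immortal solutions $\omega_s(t)$.

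The forms $\xi_s=\beta_s(0)-2\int_0^t\partial_sB(\omega_s)\,dt$ satisfy $D\xi_s=\partial_s\omega_s$. Let $p$ solve $\square p=\Lambda dJ\xi$ with $p(0)=0$, and put $\beta=\xi+dp$. By Lemma \ref{lem:linear}(1) and \eqref{eq:bochner},
\begin{equation}\label{eq:linflow}
\partial_s\omega=D\beta,\qquad \partial_t\beta=L^-\beta,\qquad \square|\beta|^2=-2|\nabla^-\beta|^2 .
\end{equation}
In particular, $\max_M|\beta_s(t)|$ is non-increasing in $t$ and at most $R$.

Call $s$ \emph{good} if $\Phi_t^*\omega_s(t)\to\omega_*$ for some $\Phi_t\in\cG$. The value $s=0$ is good. We shall find $c\in(0,1]$, depending only on $\omega_*$ and $R$, such that whenever $s_0$ is good, so is every $s\le1$ in $[s_0,s_0+c]$.

Let $s_0$ be good and let $t_j\to\infty$. For $t\in[0,3]$, let $\omega^j_s(t)$ and $\beta^j_s(t)$ be the pull-backs by $\Phi_{t_j}$ of $\omega_s(t_j+t)$ and $\beta_s(t_j+t)$. Then $\omega^j_{s_0}(t)\to\omega_*(t)$ smoothly. By Lemma \ref{lem:distance}(2), we can choose local closed forms $\Omega^j_{s_0}$ for $\omega^j_{s_0}$ which solve $\partial_t\Omega=-2\rho$ and converge smoothly to those of $\omega_*(t)$. Put
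\[
\sigma^j_s=d\int_{s_0}^s\beta^j_r\,dr .
\]
The forms $\Omega^j_s=\Omega^j_{s_0}+\sigma_s^j$ have $(1,1)$-part $\omega^j_s$, and they also solve $\partial_t\Omega=-2\rho$. We claim that, for a suitable $c$ and all large $j$,
\begin{equation}\label{eq:claim}
|\sigma^j_s(t)|_{\omega_*(t)}\le\tfrac14\qquad\text{for } s_0\le s\le s_0+c,\quad s-s_0\le t\le3 .
\end{equation}

Suppose that this holds for $s\le s_1$. For such $s$, Lemma \ref{lem:regularity} and then the interior Schauder estimates for \eqref{eq:linflow} give
\begin{equation}\label{eq:smoothing}
|\partial^m\Omega^j_s|+|\partial^m\beta^j_s|\le C(m)\,(t-s+s_0)^{-m/2},
\end{equation}
with constants depending only on $m$, $\omega_*$ and $R$. Hence, for $s\le s_1$ and $t\ge s-s_0$,
\[
|\sigma^j_s(t)|\le C\int_{s_0}^s(s-r)^{-1/2}dr\le2C\sqrt c .
\]
We choose $c$ with $2C\sqrt c\le\frac18$, and \eqref{eq:claim} follows by continuity in $s_1$. By \eqref{eq:smoothing}, all derivatives of $\omega^j_s$ and $\beta^j_s$ are then bounded for $t\in[2,3]$, uniformly in $j$ and $s$.

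Fix $s$, and take any subsequential limit of $(\omega^j_s,\beta^j_s)$ on $M\times[2,3]$. By monotonicity, $\max_M|\beta|$ is constant in time in the limit. The strong maximum principle and \eqref{eq:linflow} give $\nabla^-\beta=0$, so Lemma \ref{lem:parallel} applies to the limit.

We now set $t=3$. Let $X^j_s$ be the image of the vector field $-\frac12J\beta^j_s$ under a fixed continuous linear projection onto the finite dimensional space of real holomorphic vector fields. By the previous paragraph, the forms
\[
\partial_s\omega^j_s-\Lie_{X^j_s}\omega^j_s
\]
tend to zero in $C^\infty$ for each $s$. They are also uniformly bounded in every $C^m$ norm. Let $\Theta^j_s$ be the flow of $-X^j_s$ starting at $s=s_0$. These automorphisms stay in a compact subset of $\Aut_0(M)$. By dominated convergence,
\[
(\Theta^j_s)^*\omega^j_s(3)-\omega^j_{s_0}(3)\to0 .
\]
So, for each $s$, a subsequence of $\omega^j_s(3)$ converges to the pull-back of $\omega_*$ by an element of $\Aut_0(M)$. The limit belongs to the Aeppli class, hence to $\cO$. As the sequence $t_j$ was arbitrary, $s$ is good.

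After finitely many steps we find that $s=1$ is good. At each step, \eqref{eq:claim} also gives $\frac12\omega_{s_0}(t)\le\omega_s(t)\le2\omega_{s_0}(t)$ for large $t$. This proves the last statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Let $r_\infty$ be the limit of the non-increasing function $\dist(\omega(t),\cO)$. Suppose that $r_\infty\ge\varepsilon$. For some $t_0$ there is a path of length less than $r_\infty+\varepsilon/4$ from a point of $\cO$ to $\omega(t_0)$. Let $\omega'$ be the metric reached on this path after length $\varepsilon/2$. Then
\[
\dist(\omega',\cO)\le\varepsilon/2,\qquad \dist(\omega',\omega(t_0))<r_\infty-\varepsilon/4 .
\]
By Propositions \ref{prop:immortal} and \ref{prop:local} and Lemma \ref{lem:distance}(2), the solution $\omega'(t)$ is immortal and $\dist(\omega'(t),\cO)\to0$. Theorem \ref{thm:contraction} gives
\[
\dist(\omega(t_0+t),\cO)\le r_\infty-\varepsilon/4+\dist(\omega'(t),\cO),
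\]
which is impossible for large $t$. So $r_\infty<\varepsilon$, and Proposition \ref{prop:local} proves the first statement.

Suppose now that $\omega_*$ is BHE. For large $t$, both $\omega(t)$ and $\Phi_t^*\omega(t)$ are uniformly equivalent to $\omega_*$. So the biholomorphisms $\Phi_t$ and their inverses are uniformly Lipschitz, and they form a relatively compact subset of $\cG$. Hence every sequence $\omega(t_j)$ with $t_j\to\infty$ has a subsequence converging smoothly to a point $\omega_\infty\in\cO$. Each such $\omega_\infty$ is a fixed point of the flow. By Theorem \ref{thm:contraction}, $\dist(\omega(t),\omega_\infty)$ is non-increasing, so it tends to zero. Therefore there is only one limit point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
A BHE metric is a steady soliton and forces $c_1(M)=0$, so it suffices to treat solitons. The solution starting at $\omega$ is immortal and consists of pull-backs of $\omega$ by elements of $\Aut_0(M)$. By Theorem \ref{thm:flow} with $\omega_*=\omega'$, there are $\Phi_j\in\Aut_0(M)$ with $\Phi_j^*\omega\to\omega'$. The maps $\Phi_j$ and their inverses are uniformly Lipschitz. So a subsequence converges to some $\Phi\in\Aut_0(M)$, and $\Phi^*\omega=\omega'$.
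\end{proof}

\begin{remark}
The volume, the Bismut holonomy and all other invariants of a BHE metric under holomorphic isometries are thus determined by the complex structure and the Aeppli class. In particular, up to automorphisms, each metric constructed in \cite{ALL,PR} is the only BHE metric, and the only steady soliton, in its class.
\end{remark}

We end with two consequences. For Hopf surfaces, the first one recovers the uniqueness theorem of \cite{ZZ}.

\begin{corollary}
If $c_1(M)=0$ and the Aeppli group $H^{1,1}_A(M)$ is one-dimensional, then $M$ has at most one steady soliton up to scaling and automorphisms.
\end{corollary}

\begin{proof}
No metric has the form $D\alpha$, since $d\alpha$ would then be an exact symplectic form on a compact manifold. As positive combinations of pluriclosed metrics are pluriclosed metrics, the classes of any two of them are positive multiples of each other. We rescale and apply Theorem \ref{thm:unique}.
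\end{proof}

The second is an analogue of the theorem of Fujiki and Lieberman on automorphisms preserving a K\"ahler class.

\begin{corollary}
Let $\omega$ be a BHE metric on $M$. Every biholomorphism preserving its Aeppli class is the composition of a holomorphic isometry and an element of $\Aut_0(M)$. In particular, these biholomorphisms lie in finitely many connected components of $\Aut(M)$.
\end{corollary}

\begin{proof}
If $\Theta$ preserves the class, Theorem \ref{thm:unique} gives $\Theta^*\omega=\Phi^*\omega$ with $\Phi\in\Aut_0(M)$. So $\Theta\circ\Phi^{-1}$ belongs to the group of holomorphic isometries, which is compact.
\end{proof}

\end{document}
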